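\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ra}{\rightarrow}

\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\cliff}{Cliff}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\aut}{Aut}

\title{Abelian subvarieties of Jacobians have exponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian subvariety of dimension $m$, with $1\leq m\leq \frac g2$, in the Jacobian of any smooth complex curve of genus $g$. We show that the polarization induced on $A$ has degree greater than $2^{m/18}$. Double coverings give degree $2^m$, so the exponential order is the correct one. We also characterize the Prym varieties of coverings of small degree of elliptic curves, and we show that the global Prym--Torelli theorem fails for such coverings in large degree.
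\end{abstract}

\maketitle

\section{Introduction}

A covering of curves $C\ra Y$ splits the Jacobian $J(C)$ into two complementary abelian subvarieties, the image of $J(Y)$ and the Prym variety. The Prym--Torelli problem asks whether the second one, with its induced polarization, remembers the covering. For double coverings of elliptic curves with at least $6$ branch points, Marcucci and Naranjo \cite{MN} proved this generically, completing the work of Marcucci and Pirola \cite{MP}. The global statement is due to Ikeda \cite{Ikeda}, and to Naranjo and Ortega \cite{NO} over a base of any positive genus. For cyclic coverings see the recent paper \cite{BS}.

Behind this problem lies a more basic one: which polarized abelian varieties can occur inside a Jacobian at all? Define the \emph{degree} of an abelian subvariety $A\subset J(C)$ by
\[
\deg A:=h^0(A,\Theta|_A)=d_1\cdots d_m,
\]
where $(d_1,\dots,d_m)$ is the type of $\Theta|_A$. Then $A$ and its complement have the same degree and meet in $(\deg A)^2$ points. Among arbitrary principally polarized abelian varieties every type occurs for every $m\leq \frac g2$. For Jacobians, the irreducibility of the theta divisor says that $\deg A\geq 2$. Our main result is a quantitative form of this classical fact, valid for every curve.

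\begin{theorem}\label{theo:main}
Let $C$ be a smooth complex projective curve of genus $g$ and let $A\subset J(C)$ be an abelian subvariety of dimension $m$, with $1\leq m\leq \frac g2$. Then
\[
\deg A>2^{m/18}.
\]
\end{theorem}

For every $g\geq 2m$, a ramified double covering of a curve of genus $m$ gives an example with $\deg A=2^m$. So the exponential growth is optimal, although we do not claim this for the constant $\frac1{18}$. As a consequence, gluing two abelian varieties along a subgroup whose order is subexponential in their dimensions never produces a Jacobian, once the dimensions are large. In particular, type $(1,\dots,1,d)$ forces $m<18\log_2d$. We also get a lower bound for resultants attached to endomorphisms of Jacobians (see Corollary \ref{cor:resultant}).

To our knowledge, no bound growing with $m$ was available in the literature for arbitrary curves. Subvarieties of exponent $2$ come from double coverings by the Torelli theorem (see \cite{HL} and \cite{Bor}). Debarre \cite{Deb88} studied the varieties obtained by gluing along small subgroups. Their theta divisors can be as singular as those of Jacobians, so the Andreotti--Mayer condition does not rule them out. The Castelnuovo type bounds of \cite{Deb94} and \cite{PP} control the genus of a curve in an abelian variety by its degree with respect to an integral polarization, and they give no restriction when $m$ is close to $\frac g2$.

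When the degree is small compared with the genus, one can say where the subvariety comes from.

\begin{theorem}\label{theo:cover}
Let $0\neq A\subsetneq J(C)$ be an abelian subvariety with $\deg A\leq g-\dim A$. Then there is a covering $f\colon C\ra Y$ of degree at least $2$ such that $A\subset f^*J(Y)$ and the class of $\Theta|_A$ is divisible by $\deg f$.
\end{theorem}

It follows that, for $g\geq 2^m+m$, double coverings are exactly the examples of minimal degree. It also follows that a polarized abelian variety of type $(1,\dots,1,d)$ and dimension at least $d\geq2$ lies in a Jacobian only as the Prym variety of a covering of an elliptic curve (see Corollary \ref{cor:elliptic}). For coverings of large degree the picture changes, and the global theorem of \cite{Ikeda} does not extend. We call a covering of an elliptic curve \emph{primitive} if it does not factor through an isogeny of degree greater than $1$.

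\begin{theorem}\label{theo:fail}
For every $g\geq 4$ there are arbitrarily large finite sets of pairwise non-isomorphic primitive coverings $C\ra E$, with $C$ of genus $g$ and $E$ elliptic, which have the same degree and isomorphic polarized Prym varieties.
\end{theorem}

The proof of Theorem \ref{theo:main} plays two estimates against each other. In Section \ref{sec:theta} we show that a linear series of large dimension and small Clifford index forces $\deg A$ to be exponential. This uses a point of high multiplicity of the theta divisor. In Section \ref{sec:normal} we bound $\deg A$ from below by the slopes of the normal bundle of $C$ in the dual of $A$. This bound is exponential when most slopes are bounded away from $e=2.718\ldots$ from above. In Section \ref{sec:proof} we see that, if the first estimate does not apply, most slopes are at least a number close to $3$. Theorems \ref{theo:cover} and \ref{theo:fail} are proved in Section \ref{sec:coverings}.

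\section{Notation and preliminaries}\label{sec:notation}

The ground field is $\C$. The following notation is kept throughout, and the facts recalled here can be found in \cite[Sections 12.1 and 12.3]{BL}.
\begin{itemize}
\item $C$ is a smooth connected projective curve of genus $g\geq2$, and $(J,\Theta)$ is its Jacobian. We identify $T_0J$ with $H^0(\omega_C)^*$. We also write $\Theta$ for the divisor $W_{g-1}(C)\subset\pic^{g-1}(C)$.
\item $A\subset J$ is an abelian subvariety of dimension $m$, with $0<m<g$. Its complement is $P$, and $D:=\deg A$. The group $A\cap P$ is the kernel of both polarizations $\Theta|_A$ and $\Theta|_P$. It has order $D^2$, and $\deg P=D$.
\item The addition map $A\times P\ra J$ pulls back any translate of $\cO(\Theta)$ to an exterior product $L_A\boxtimes L_P$, with $h^0(L_A)=h^0(L_P)=D$.
\item $B:=J/P$ is the dual of $A$, and $u\colon C\ra B$ is induced by an Abel map. The pullback $u^*\colon A=\pic^0(B)\ra J$ is the inclusion, up to the sign in the identification of $J$ with its dual.
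\item $W\subset H^0(\omega_C)$ is the annihilator of $T_0P$, so that $W=H^0(\Omega^1_B)$. Similarly, $W'$ is the annihilator of $T_0A$. Their dimensions are $m$ and $g-m$.
\item For a covering $f\colon C\ra Y$, the map $f^*\colon J(Y)\ra J$ pulls back the class of $\Theta$ to $\deg f$ times the principal polarization. The Prym variety of $f$ is the complement of $f^*J(Y)$.
\end{itemize}

The projection $A\ra B$ is an isogeny of degree $D^2$. Let $\ell\in H^2(B,\Q)$ be the ample class whose pullback to $A$ is $\Theta|_A$.

\begin{lemma}\label{lemma:class}
We have
\[
\frac{\ell^m}{m!}=\frac1D,\qquad u_*[C]=D\,\frac{\ell^{m-1}}{(m-1)!},\qquad \deg u^*\ell=m.
\]
\end{lemma}
\begin{proof}
The first equality follows from $D^2\ell^m=(\Theta|_A)^m=m!\,D$. The decomposition $T_0J=T_0A\oplus T_0P$ is orthogonal, so in suitable linear coordinates
\[
\Theta=\frac i2\sum_{k=1}^g dz_k\wedge d\bar z_k,\qquad \ell=\frac i2\sum_{k=1}^m dz_k\wedge d\bar z_k.
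\]
Let $\eta$ be a constant $2$-form on $B$, and let $\tau$ be the sum of its coefficients on the forms $\frac i2dz_k\wedge d\bar z_k$. Poincar\'e's formula $[C]=\Theta^{g-1}/(g-1)!$ gives $\int_Cu^*\eta=\tau$, whereas $\int_B\eta\wedge\ell^{m-1}/(m-1)!=\tau/D$. This proves the other two equalities.
\end{proof}

\section{Singular points of the theta divisor}\label{sec:theta}

On $A\times P$ the theta function is a sum of $D$ products $\alpha(x)\beta(y)$. We bound the number of terms in such a sum by counting partial derivatives of the tangent cone at a singular point. This way of counting is borrowed from algebraic complexity theory (see \cite{NW}). We start with the tangent cone itself.

\begin{lemma}\label{lemma:derivatives}
Let $z\in\pic^{g-1}(C)$ with $h^0(z)=n\geq1$. Let $s_1,\dots,s_n$ and $t_1,\dots,t_n$ be bases of $H^0(z)$ and $H^0(\omega_C\otimes z^{-1})$, and let $U\subset H^0(\omega_C)$ be the span of the products $s_it_j$. Regard
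\[
F:=\det(s_it_j)\in\sym^nU
\]
as a polynomial on $U^*$. Then the partial derivatives of $F$ of all orders, including $F$ itself, span a space of dimension at least $2^n$.
\end{lemma}
\begin{proof}
A change of bases multiplies $F$ by a non-zero constant. So we may fix a point of $C$ and assume that the $s_i$ and the $t_j$ vanish there to orders $a_1<\dots<a_n$ and $b_1<\dots<b_n$. Choose a basis $\{w_k\}$ of $U$ with distinct vanishing orders, indexed by these orders. Then $s_it_j$ is a linear combination of the $w_k$ with $k\geq a_i+b_j$, and the coefficient of $w_{a_i+b_j}$ is non-zero.

We order the monomials $\prod_i w_{k_i}$ as follows. A smaller value of $\sum k_i$ gives a larger monomial. For equal values, a larger value of $\sum k_i^2$ gives a larger monomial. Remaining ties are broken lexicographically. This total order is compatible with multiplication.

A monomial in the expansion of $F$ comes from a permutation $\sigma$ and indices $k_i\geq a_i+b_{\sigma(i)}$. The sum $\sum k_i$ is minimal exactly when all these are equalities. Moreover $\sum(a_i+b_{\sigma(i)})^2$ attains its maximum only at the identity, by the rearrangement inequality. Hence the leading monomial of $F$ is $\prod_i w_{a_i+b_i}$, a product of $n$ distinct variables. If we differentiate $F$ with respect to a subset of these variables, the leading monomial of the result is the product of the remaining ones. These $2^n$ derivatives are therefore linearly independent.
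\end{proof}

The next step is to find a singular point whose tangent cone is seen in full from both $A$ and $P$.

\begin{prop}\label{prop:theta}
Assume $m\leq\frac g2$. Let $n\geq1$, and suppose that there is a line bundle $N$ on $C$ such that
\[
h^0(N)\geq n,\qquad h^1(N)\geq n,\qquad h^0(N)+h^1(N)\geq g-m+2n.
\]
Then $D\geq 2^n$.
\end{prop}
\begin{proof}
Take general effective divisors $Z_1$ and $Z_2$ of degrees $h^0(N)-n$ and $h^1(N)-n$, and set $z:=N(Z_2-Z_1)$. By Riemann--Roch, $z$ has degree $g-1$. Since $h^0(N(-Z_1))=n$, we have $h^1(N(-Z_1))=h^1(N)$. The generality of $Z_2$ then gives $h^1(z)=n$, and so $h^0(z)=n$. Comparing dimensions, we get
\[
H^0(z)=H^0(z(-Z_2)),\qquad H^0(\omega_C\otimes z^{-1})=H^0(\omega_C\otimes z^{-1}(-Z_1)).
\]
Thus, with the notation of Lemma \ref{lemma:derivatives}, every form in $U$ vanishes on $Z_1+Z_2$. This is a general divisor of degree at least $g-m=\max(\dim W,\dim W')$, so no non-zero form in $W$ or in $W'$ vanishes on it. Therefore $U\cap W=U\cap W'=0$. Dually, the projection $T_0J\ra U^*$ is surjective both on $T_0A$ and on $T_0P$. Choose linear sections $\sigma_A\colon U^*\ra T_0A$ and $\sigma_P\colon U^*\ra T_0P$ of these two surjections.

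Let $\theta$ be a local equation of $\Theta$ at $z$, written as a power series on $T_0J$. By the Riemann--Kempf singularity theorem (see \cite{Kempf} or \cite[Chapter VI]{ACGH}), its term of lowest degree is a non-zero multiple of $F$. On the other hand, the pullback of $\Theta-z$ to $A\times P$ is defined by an element of $H^0(L_A)\otimes H^0(L_P)$. Hence, after multiplying $\theta(\sigma_Ax+\sigma_Py)$ by a unit, we obtain a power series on $U^*\times U^*$ of the form
\[
G(x,y)=\sum_{j=1}^D\alpha_j(x)\beta_j(y)=F(x+y)+(\text{terms of degree}>n).
\]
For every multi-index $I$, the series
\[
(\partial_y^IG)(x,0)=(\partial^IF)(x)+(\text{terms of degree}>n-|I|)
\]
belongs to the span of $\alpha_1,\dots,\alpha_D$. By Lemma \ref{lemma:derivatives}, there are $2^n$ of these series whose lowest terms are linearly independent. These series are themselves linearly independent, so $D\geq2^n$.
\end{proof}

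\begin{rmk}\label{rmk:two}
Taking $N=\cO_C$ and $n=1$ we recover the classical inequality $D\geq2$.
\end{rmk}

\section{The normal bundle}\label{sec:normal}

In this section we assume $m\geq2$. The \emph{normal bundle} $\cN$ of $u\colon C\ra B$ is defined by
\[
\cN^*:=\ker\bigl(W\otimes\cO_C\ra\omega_C\bigr).
\]
We do not assume that $u$ is birational onto its image, or that it is an immersion. In all cases $\cN^*$ is a subbundle of rank $m-1$ of $W\otimes\cO_C$, so $\cN$ is globally generated. Also $H^0(\cN^*)=0$, because $W$ injects into $H^0(\omega_C)$. We denote by
\[
\mu_1\leq\mu_2\leq\dots\leq\mu_{m-1}
\]
the slopes of the Harder--Narasimhan filtration of $\cN$, each repeated according to the rank of the corresponding graded piece.

\begin{lemma}\label{lemma:quotient}
If $Q$ is a quotient bundle of $\cN$ of rank $r\geq1$, then $h^0(\det Q)\geq r+1$ and $\deg Q\geq2r$. In particular $\mu_1\geq2$.
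\end{lemma}
\begin{proof}
On a curve, a globally generated bundle of rank $r$ is generated by $r+1$ general sections. Dualizing such a surjection gives an exact sequence
\[
0\ra Q^*\ra\cO_C^{\oplus(r+1)}\ra\det Q\ra0.
\]
Since $H^0(Q^*)\subset H^0(\cN^*)=0$, we get $h^0(\det Q)\geq r+1$. If $\det Q$ is special, Clifford's theorem gives $\deg Q\geq2r$. Otherwise $\deg Q\geq g+r>2r$.
\end{proof}

By Lemma \ref{lemma:class}, the degree of $\ell$ on $C$ does not depend on $D$, while its volume is proportional to $\frac1D$. So we can bound $D$ from below by counting sections according to their order of vanishing along the curve. Counts of this kind are standard in the theory of Seshadri constants (see \cite[Chapter 5]{Laz}).

\begin{prop}\label{prop:volume}
We have
\[
D\geq\frac{m!}{m^m}\,\mu_1\mu_2\cdots\mu_{m-1}.
\]
\end{prop}
\begin{proof}
Let $k$ be a sufficiently divisible positive integer and let $M$ be a line bundle on $B$ of class $k\ell$. By Lemma \ref{lemma:class},
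\[
h^0(B,M)=\frac{k^m}{D},\qquad \deg u^*M=km.
\]
Let $V_j\subset H^0(B,M)$ be the space of sections with multiplicity at least $j$ at every point of $u(C)$. Then $V_0=H^0(B,M)$, and $V_j=0$ for large $j$. Taking the Taylor term of order $j$ defines a linear map
\[
V_j\ra H^0(C,\sym^jW\otimes u^*M)
\]
with kernel $V_{j+1}$.

We claim that its image lies in $H^0(\sym^j\cN^*\otimes u^*M)$. At a general point $x\in C$, the curve $u(C)$ is smooth at $u(x)$, and its conormal space there is the fibre $\cN^*_x\subset W$. Near $u(x)$ a section in $V_j$ belongs to the $j$-th power of the ideal of $u(C)$. So its Taylor term of order $j$ lies in $\sym^j\cN_x^*\otimes M_{u(x)}$. As $\sym^j\cN^*$ is a subbundle of $\sym^jW\otimes\cO_C$, the claim follows. Hence
\begin{equation}\label{eq:count}
\frac{k^m}{D}\leq\sum_{j\geq0}h^0(C,\sym^j\cN^*\otimes u^*M).
\end{equation}

In characteristic zero, tensor products and symmetric powers of semistable bundles on a curve are semistable (see \cite[Section 6.4]{Laz}). Thus $\sym^j\cN^*\otimes u^*M$ has a filtration with semistable quotients whose slopes, repeated according to rank, are the numbers
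\[
km-\alpha\cdot\mu=km-\sum_i\alpha_i\mu_i,\qquad \alpha\in\Z_{\geq0}^{m-1},\quad |\alpha|=j.
\]
A semistable bundle of rank $\rho$ and slope $\lambda$ has no sections if $\lambda<0$. If $\lambda\geq0$, it has at most $\rho(\lambda+1)$ independent sections, since no non-zero section vanishes at $\lfloor\lambda\rfloor+1$ points. So \eqref{eq:count} gives
\[
\frac{k^m}{D}\leq\sum_{\substack{\alpha\in\Z_{\geq0}^{m-1}\\ \alpha\cdot\mu\leq km}}(km-\alpha\cdot\mu+1).
\]
All the $\mu_i$ are positive. Dividing by $k^m$ and letting $k$ tend to infinity, we obtain
\[
\frac1D\leq\int_{\{x\geq0,\ x\cdot\mu\leq m\}}(m-x\cdot\mu)\,dx=\frac{m^m}{m!\,\mu_1\cdots\mu_{m-1}}.\qedhere
\]
\end{proof}

\begin{rmk}
For a smooth curve on an abelian surface we have $\mu_1=2g-2$, and the proposition reads $D\geq g-1$. This is an equality, by adjunction.
\end{rmk}

\section{Proof of the main theorem}\label{sec:proof}

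We now prove Theorem \ref{theo:main}. Assume $1\leq m\leq\frac g2$, and let $\nu$ be the integer such that
\[
2^\nu\leq D<2^{\nu+1}.
\]
By Remark \ref{rmk:two}, $\nu\geq1$. It is enough to show that $\nu>\frac m{18}$. Suppose, on the contrary, that $\nu\leq\frac m{18}$. In particular $m\geq18$. We claim that
\begin{equation}\label{eq:slopes}
\mu_i\geq3-\frac{2\nu}{m}\geq\frac{26}{9}\qquad\text{for }\nu\leq i\leq m-1.
\end{equation}

Fix such an index $i$. Let $Q$ be the quotient of $\cN$ formed by all the Harder--Narasimhan pieces of slope at most $\mu_i$. Its rank $r$ and its degree $\delta$ satisfy $\nu\leq r\leq m-1$ and $\delta\leq r\mu_i$. Set $N:=\det Q$. By Lemma \ref{lemma:quotient} and Riemann--Roch,
\[
h^0(N)\geq r+1\geq\nu+1,\qquad h^1(N)\geq g+r-\delta.
\]
Since $D<2^{\nu+1}$, the bundle $N$ does not satisfy the hypotheses of Proposition \ref{prop:theta} with $n=\nu+1$. There are two possibilities.
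\begin{itemize}
\item $h^1(N)\leq\nu$. Then $\delta\geq g+r-\nu\geq2m+r-\nu\geq2r+m-2\nu$.
\item $h^0(N)+h^1(N)\leq g-m+2\nu+1$. The left hand side is at least $g+2r+1-\delta$, so again $\delta\geq2r+m-2\nu$.
\end{itemize}
In both cases
\[
\mu_i\geq\frac\delta r\geq2+\frac{m-2\nu}{r}\geq3-\frac{2\nu}{m},
\]
which proves \eqref{eq:slopes}.

The estimate \eqref{eq:slopes} applies to $m-\nu\geq\frac{17}{18}m$ slopes. The other $\nu-1$ slopes are at least $2$, by Lemma \ref{lemma:quotient}. Proposition \ref{prop:volume} and Stirling's inequality $m!\geq\sqrt{2\pi m}\,(m/e)^m$ now give
\[
D\geq\sqrt{2\pi m}\;2^{\nu-1}\left(\frac1e\Bigl(\frac{26}{9}\Bigr)^{17/18}\right)^{m}.
\]
We have $\log\frac{26}9>1.06>\frac{18}{17}$, so the last factor is greater than $1$. Moreover $\sqrt{2\pi m}>4$. Hence $D>2^{\nu+1}$, which is a contradiction. The theorem is proved.\qed

\medskip

Serre's ``resultant $1$'' criterion (see \cite{HL}) is a consequence of the inequality $D\geq2$. Over $\C$, Theorem \ref{theo:main} strengthens it as follows.

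\begin{cor}\label{cor:resultant}
Let $\gamma$ be an endomorphism of $J$ fixed by the Rosati involution. Suppose that its characteristic polynomial on $T_0J$ is $h_1h_2$, where $h_1,h_2\in\Z[x]$ are monic, non-constant and without common roots. Then
\[
|\res(h_1,h_2)|>2^{\min(\deg h_1,\,\deg h_2)/18}.
\]
\end{cor}
\begin{proof}
The action of $\gamma$ on $T_0J$ is self-adjoint. So the identity components $A$ and $P$ of the kernels of $h_1(\gamma)$ and $h_2(\gamma)$ are complementary, of dimensions $\deg h_1$ and $\deg h_2$. The group $A\cap P$, of order $D^2$, lies in the kernel of $h_2(\gamma)|_A$, which has order $\res(h_1,h_2)^2$. Apply the theorem to the smaller of $A$ and $P$.
\end{proof}

When the Clifford index is large compared with $m$, the normal bundle alone gives a better bound.

\begin{cor}
If $2\leq m\leq\frac g2$, then
\[
\deg A\geq\left(\frac{\cliff(C)+2m-2}{e\,(m-1)}\right)^{m-1}.
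\]
\end{cor}
\begin{proof}
Let $Q$ be a quotient of $\cN$ of slope $\mu_1$ and rank $r$, so that $h^0(\det Q)\geq r+1\geq2$. If $h^1(\det Q)\geq2$, then $\deg Q\geq2r+\cliff(C)$ by the definition of the Clifford index. Otherwise $\deg Q\geq g+r-1\geq2r+\frac g2$, which gives the same inequality because $\cliff(C)\leq\frac{g-1}2$. Hence $\mu_1\geq2+\cliff(C)/(m-1)$. We conclude by Proposition \ref{prop:volume} and the inequality $m!/m^m\geq e^{1-m}$.
\end{proof}

\begin{rmk}
The inequality $\deg A\geq2^m$ does not always hold. A smooth curve in a polarization of type $(1,3)$ on an abelian surface gives $g=4$, $m=2$ and $\deg A=3$. We do not know whether $\deg A\geq2^{m-o(m)}$.
\end{rmk}

\section{Prym varieties of coverings}\label{sec:coverings}

In this section $m$ is not required to be at most $\frac g2$.

\begin{proof}[Proof of Theorem \ref{theo:cover}]
Let $Y$ be the normalization of $u(C)$, and write $u=v\circ f$ with $f\colon C\ra Y$. The inclusion of $A$ in $J$ factors as $f^*\circ v^*$. So $v^*$ embeds $A$ in $J(Y)$, and
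\begin{equation}\label{eq:divisible}
\Theta|_A\equiv(\deg f)\,\Theta_Y|_A.
\end{equation}
It remains to see that $\deg f\geq2$. Suppose that $u$ is birational onto its image, so that $m\geq2$. If $m=2$, Lemma \ref{lemma:class} gives $u(C)^2=2D$. By adjunction $D\geq g-1$, against the hypothesis. So we may assume $m\geq3$.

Fix a translate $P'\subset\pic^{g-1}(C)$ of $P$. For general $z\in P'$, the intersection $\Gamma_z:=(\Theta-z)\cap A$ is a divisor in a linear system $|L_A|\simeq\mathbb P^{D-1}$ which does not depend on $z$. It is a general fibre of the map $\Theta\ra\pic^{g-1}(C)/A$. Since $\Theta$ has rational singularities \cite{Kempf}, so does $\Gamma_z$. In particular $\Gamma_z$ is normal. By hypothesis $\dim P'\geq D$, so through a general $z$ there passes a smooth connected locally closed curve $T\subset P'$ along which the divisor $\Gamma_t=:\Gamma$ is constant.

Let $\widetilde\Gamma\ra\Gamma$ be a resolution which is an isomorphism over the smooth locus $\Gamma_0$. As $m\geq3$, we have $H^1(L_A^{-1})=H^2(L_A^{-1})=0$. Hence $\Gamma$ is connected and
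\[
H^1(\cO_{\widetilde\Gamma})=H^1(\cO_\Gamma)=H^1(\cO_A).
\]
So $\pic^0(A)\ra\pic^0(\widetilde\Gamma)$ is surjective.

For $t\in T$, the Fourier--Mukai transform of the sheaf $u_*t$ on $B$ computes the cohomology of $t\otimes\alpha$ for $\alpha\in A$. It is represented by a map between two vector bundles of the same rank on $A$, whose determinant defines $\Gamma$. Up to a shift, the transform is therefore the cokernel $\cF_t$ of this map. This is a Cohen--Macaulay sheaf of rank $1$ on $\Gamma$, so it is reflexive, and it is invertible on $\Gamma_0$. The same construction over $T$ gives a line bundle on $\Gamma_0\times T$, which extends to the smooth variety $\widetilde\Gamma\times T$. It follows that $\cF_t\simeq\cF_z\otimes\beta_t$ for some $\beta_t\in\pic^0(A)$, first on $\Gamma_0$ and then, by reflexivity, on $\Gamma$.

The Fourier--Mukai transform is an equivalence which exchanges translations and twists by $\pic^0$ (see \cite{Mukai}). Hence $u_*t$ is a translate of $u_*z$. Only finitely many translations preserve $u(C)$, because $g\geq2$. Moreover $u_*t$ determines $t$, which is the quotient of $u^*u_*t$ by its torsion. So $T$ is finite, a contradiction.
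\end{proof}

\begin{cor}\label{cor:elliptic}
\leavevmode
\begin{enumerate}
\item If $g\geq2^m+m$, then $\deg A\geq2^m$. Equality holds if and only if $A=f^*J(Y)$ for a ramified double covering $f\colon C\ra Y$.
\item Let $P\subset J(C)$ be an abelian subvariety on which $\Theta$ has type $(1,\dots,1,d)$, with $2\leq d\leq\dim P$. Then $P$ is the Prym variety of a covering of degree $d$ from $C$ to an elliptic curve.
\end{enumerate}
\end{cor}
\begin{proof}
(1) If $D\leq2^m$, Theorem \ref{theo:cover} applies, and \eqref{eq:divisible} gives $D=(\deg f)^m\,h^0(\Theta_Y|_A)$. So $D=2^m$, $\deg f=2$ and $\Theta_Y|_A$ is principal. Since $\Theta_Y$ is irreducible, $A=J(Y)$. Then $f^*$ is injective, so $f$ is ramified. The converse is clear.

(2) Apply Theorem \ref{theo:cover} to the complement $A$ of $P$. The kernel of $\Theta|_A$ is $(\Z/d)^2$, and it contains the $(\deg f)$-torsion of $A$. Hence $m=1$. So $P$ is the Prym variety of $u\colon C\ra B$, which has degree $d$ by Lemma \ref{lemma:class}.
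\end{proof}

The bound in (2) is sharp. For $d\geq3$, let $C$ be a smooth curve in a polarization of type $(1,d)$ on an abelian surface $S$. The kernel of $J(C)\ra S$ has type $(1,\dots,1,d)$ and dimension $d-1$, but it has codimension $2$.

\begin{proof}[Proof of Theorem \ref{theo:fail}]
Let $E=\C/\Z[i]$, and write $g-1=2c-b^2$ with $b\in\{0,1\}$ and $c\geq2$. Consider the polarization of $E\times E$ whose intersection numbers with the fibres of the maps $xp_1+yp_2$, for $x,y\in\Z[i]$, are the values of the Hermitian form
\[
H=\begin{pmatrix}2&b\\ b&c\end{pmatrix}.
\]
Here $p_1$ and $p_2$ are the projections. This polarization has degree $\det H=g-1\geq3$. Since $H$ does not represent $1$, it has degree at least $2$ on every elliptic curve, so it is base point free (see \cite[Section 10.1]{BL}). Let $C$ be a smooth member. It has genus $g$, and the endomorphisms $p_{j*}p_k^*$ of $E$ defined by the restrictions of the projections to $C$ are the entries of $H$.

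Set $\chi:=p_1|_C$ and $\psi:=\bigl((1+b)p_2-bp_1\bigr)|_C$. Then
\[
\chi_*\chi^*=2,\qquad \chi_*\psi^*=\psi_*\chi^*=0.
\]
Fix $k\geq1$. There are $4(k+1)$ Gaussian integers $\alpha$ with $|\alpha|^2=2\cdot5^k$, and all of them are congruent to $1+i$ modulo $2$. For each of them consider the covering
\[
\varphi_\alpha:=\chi+\alpha\psi\colon C\ra E,
\]
whose degree is $2+|\alpha|^2\deg\psi$. It is the restriction of $(1-b\alpha)p_1+(1+b)\alpha p_2$, and these two coefficients are coprime. By the Lefschetz theorem $H_1(C,\Z)$ surjects onto $H_1(E\times E,\Z)$, so $\varphi_\alpha$ is primitive. Its Prym variety is
\[
P_\alpha=\{y\in J\mid\chi_*y=-\alpha\psi_*y\}.
\]

Given two such numbers $\alpha$ and $\alpha'$, write $\alpha-\alpha'=2\beta$. The endomorphism $\tau:=1+\chi^*\beta\psi_*$ of $J$ has inverse $1-\chi^*\beta\psi_*$. For $y\in P_\alpha$ we have
\[
\psi_*\tau y=\psi_*y,\qquad \chi_*\tau y=-\alpha'\psi_*y.
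\]
Hence $\tau$ maps $P_\alpha$ isomorphically onto $P_{\alpha'}$. On $T_0P_\alpha$, the map $\tau$ leaves unchanged the component orthogonal to $\chi^*T_0E$, and it multiplies the component along $\chi^*T_0E$ by $\alpha'/\alpha$. Since $|\alpha'/\alpha|=1$, it preserves the Hermitian form of $\Theta$. So all the $P_\alpha$ are isomorphic as polarized abelian varieties.

The subvarieties $P_\alpha\subset J$ are pairwise distinct, because $(\chi_*,\psi_*)\colon J\ra E\times E$ is surjective. An isomorphism between the coverings $\varphi_\alpha$ and $\varphi_{\alpha'}$ gives an automorphism of $C$ which sends $P_\alpha$ to $P_{\alpha'}$. Hence these coverings fall into at least $4(k+1)/|\aut(C)|$ isomorphism classes, and $k$ is arbitrary.
\end{proof}

\begin{thebibliography}{ACGH85}

\bibitem[ACGH85]{ACGH}
E.~Arbarello, M.~Cornalba, P.~A. Griffiths, and J.~Harris.
\newblock {\em Geometry of algebraic curves. Vol. I}.
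\newblock Springer-Verlag, New York, 1985.

\bibitem[BL04]{BL}
C.~Birkenhake and H.~Lange.
\newblock {\em Complex abelian varieties}.
\newblock Springer-Verlag, Berlin, second edition, 2004.

\bibitem[Bor13]{Bor}
P.~Bor\'owka.
\newblock Non-simple principally polarised abelian varieties.
\newblock arXiv:1307.6591, 2013.

\bibitem[BS26]{BS}
P.~Bor\'owka and A.~Shatsila.
\newblock Generic {P}rym--{T}orelli theorem for cyclic coverings.
\newblock arXiv:2611.40838, 2026.

\bibitem[Deb88]{Deb88}
O.~Debarre.
\newblock Sur les vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier en codimension~3.
\newblock {\em Duke Math. J.}, 57:221--273, 1988.

\bibitem[Deb94]{Deb94}
O.~Debarre.
\newblock Degrees of curves in abelian varieties.
\newblock {\em Bull. Soc. Math. France}, 122:343--361, 1994.

\bibitem[HL03]{HL}
E.~W. Howe and K.~E. Lauter.
\newblock Improved upper bounds for the number of points on curves over finite fields.
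\newblock {\em Ann. Inst. Fourier}, 53:1677--1737, 2003.

\bibitem[Ike20]{Ikeda}
A.~Ikeda.
\newblock Global {P}rym--{T}orelli theorem for double coverings of elliptic curves.
\newblock {\em Algebr. Geom.}, 7:544--560, 2020.

\bibitem[Kem73]{Kempf}
G.~Kempf.
\newblock On the geometry of a theorem of {R}iemann.
\newblock {\em Ann. of Math. (2)}, 98:178--185, 1973.

\bibitem[Laz04]{Laz}
R.~Lazarsfeld.
\newblock {\em Positivity in algebraic geometry. I, II}.
\newblock Springer-Verlag, Berlin, 2004.

\bibitem[MN14]{MN}
V.~O. Marcucci and J.~C. Naranjo.
\newblock Prym varieties of double coverings of elliptic curves.
\newblock {\em Int. Math. Res. Not.}, (6):1689--1698, 2014.

\bibitem[MP12]{MP}
V.~O. Marcucci and G.~P. Pirola.
\newblock Generic {T}orelli theorem for {P}rym varieties of ramified coverings.
\newblock {\em Compos. Math.}, 148:1147--1170, 2012.

\bibitem[Muk81]{Mukai}
S.~Mukai.
\newblock Duality between {$D(X)$} and {$D(\hat X)$} with its application to {P}icard sheaves.
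\newblock {\em Nagoya Math. J.}, 81:153--175, 1981.

\bibitem[NO22]{NO}
J.~C. Naranjo and A.~Ortega.
\newblock Global {P}rym--{T}orelli for double coverings ramified in at least six points.
\newblock {\em J. Algebraic Geom.}, 31:387--396, 2022.

\bibitem[NW97]{NW}
N.~Nisan and A.~Wigderson.
\newblock Lower bounds on arithmetic circuits via partial derivatives.
\newblock {\em Comput. Complexity}, 6:217--234, 1997.

\bibitem[PP08]{PP}
G.~Pareschi and M.~Popa.
\newblock Castelnuovo theory and the geometric {S}chottky problem.
\newblock {\em J. Reine Angew. Math.}, 615:25--44, 2008.

\end{thebibliography}
\end{document}
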